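\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\new}{\mathrm{new}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Density of rational curves]{Density of rational curves\\ on abelian fibered Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

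\begin{abstract}
We prove that rational curves are dense, for the Euclidean topology, on every Calabi--Yau manifold fibered in simple abelian varieties of dimension at least two. The base has arbitrary dimension and singularities, multiple fibers are allowed, and no section is assumed. The curves are obtained from Hodge classes, by means of the Ax--Schanuel theorem.
\end{abstract}

\maketitle

\section{Introduction}

Our main result says that a large class of fibered Calabi--Yau manifolds has rational curves in every open set.

\begin{theorem}\label{thm:main}
Let $X$ be a Calabi--Yau manifold and let $f\colon X\dashrightarrow B$ be an abelian fibration of relative dimension $g\ge2$. Suppose that at least one smooth fiber is a simple abelian variety. Then the union of the rational curves of $X$ is dense in $X$ for the Euclidean topology.
\end{theorem}

Here a \emph{Calabi--Yau manifold} is a projective manifold whose canonical bundle is trivial and whose fundamental group is finite. An \emph{abelian fibration} is a rational map which restricts to a smooth proper morphism $X^\circ\to B^\circ$ between non-empty Zariski open sets, with abelian varieties as fibers. These are the \emph{smooth fibers} of $f$.

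Every Calabi--Yau manifold is conjectured to contain a rational curve, and one expects these curves to be dense. Extending work of Oguiso \cite{Ogu93} on threefolds, Diverio, Fontanari and Martinelli \cite{DFM16} found a rational curve in two cases: when $X$ is elliptic, and when $X$ is fibered in abelian varieties over a curve. Anella \cite{Ane18} extended this to singular varieties. Lazi\'c and Peternell \cite{LP18} found a uniruled divisor when $X$ is covered by elliptic curves.

Density is a problem of a different nature. Since $X$ is not uniruled, its rational curves of bounded degree lie in a proper subvariety, so one has to construct curves of unbounded degree. For $K3$ surfaces see \cite{BoT00,CL13,CGL22}, and for Zariski density on holomorphic symplectic manifolds see \cite{BMP25}. The arguments there rest largely on deforming the variety. Theorem \ref{thm:main} applies to each individual $X$, in any dimension.

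For $\dim B=1$ and simple fibers, it strengthens the existence of one rational multi-section proved in \cite{DFM16}. Indeed, a rational curve meeting a smooth fiber cannot be contained in it.

\begin{corollary}
Let $X\to C$ be a fibration of a Calabi--Yau manifold of dimension at least three onto a curve, with a simple abelian variety as very general fiber. Then the rational multi-sections are dense in $X$.
\end{corollary}

As $f$ is only required to be a rational map, we may also apply the theorem to the quotient of $X^\circ$ by an abelian subscheme.

\begin{corollary}
Let $f\colon X\dashrightarrow B$ be an abelian fibration of a Calabi--Yau manifold. Suppose that the Albanese variety of the generic fiber contains a geometrically simple abelian subvariety of dimension at least two, defined over $\C(B)$. Then rational curves are dense in $X$.
\end{corollary}

\begin{remark}
Smoothness of $X$ cannot be weakened to terminal singularities. Let $A$ be a very general abelian threefold and $C$ an elliptic curve. The terminal fourfold $(A\times C)/\pm1$ is simply connected, has trivial canonical bundle, and is fibered over $\PP^1$ with fiber $A$. It has only finitely many rational curves, because $A/\pm1$ has none \cite{Pir89}.

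We do not treat $g=1$, where the dimension count below falls short by one. Nor does the method say anything about manifolds without a fibration.
\end{remark}

Our curves will be sections of $f$ over rational curves in $B$. Multiple fibers obstruct such sections locally. The second result of the paper removes this obstruction, with no assumption on the fibers.

\begin{theorem}\label{thm:base}
Let $f\colon X\dashrightarrow B$ be an abelian fibration of a Calabi--Yau manifold. Then $B$ is covered by rational curves $\PP^1\to B$ which lift to $X$ locally at every point. More precisely, there is a free admissible curve in the sense of Subsection \ref{sec:not}.
\end{theorem}

Let us describe the proof of Theorem \ref{thm:main}. Sections over a curve $u\colon\PP^1\to B$ correspond to Hodge classes in a Hodge structure of weight two. Triviality of $K_X$ implies that $u$ has at least $h^{2,0}+\dim X$ parameters, so Hodge classes should appear for a dense set of $u$. The difficulty is that this surplus does not grow with the degree of $u$, so transversality has to be proved exactly. We do this by composing $u$ with polynomials. This makes the monodromy computable by middle convolution, gives an infinitesimal Torelli theorem, and disposes of the torsor class.

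The use of Ax--Schanuel to pass from large monodromy to density goes back to \cite{ACZ20,BKU24,ES22,KU23}, and the last step is Green's density criterion. For Noether--Lefschetz loci of elliptic surfaces see \cite{Cox90}, and for large monodromy of twists see \cite{Kat02}. Moving a multi-section by the group law is the method of \cite{BoT00}. Theorem \ref{thm:base} rests on the logarithmic bend and break theorem in the recent preprint of Chen and Tseng \cite{CT26}, which builds on \cite{GX26}.

\subsection{Notation and conventions}\label{sec:not}
The ground field is $\C$, and ``dense'' refers to the Euclidean topology unless stated otherwise. We put $n=\dim X$ and $b=\dim B=n-g$, and we fix a holomorphic volume form $\Omega$ on $X$. If one smooth fiber is simple, so is the very general one, so we are free to shrink $B^\circ$.

We may thus assume that $X^\circ$ is a torsor under an abelian scheme $\cA\to B^\circ$ and has a finite \'etale multi-section, of degree $N$ say. Summing the differences with its points gives a finite \'etale map
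$$\mu\colon X^\circ\to\cA,\qquad \mu(x+a)=\mu(x)+Na .$$
Let $\Lambda$ be the local system of first homology groups of $\cA$. We regard $\VV=\Lambda\otimes\Q$ as a polarized variation of Hodge structure of weight one, and we use the same letters for pull-backs.

We choose the model $B$ smooth and projective, such that $\Delta=B\setminus B^\circ$ is a divisor and every prime divisor $F\subset X\setminus X^\circ$ dominates a component of $\Delta$. Outside a closed subset of codimension at least two in $X$, every point of $X\setminus X^\circ$ lies on a single such $F$, and there are local coordinates with
\begin{equation}\label{eq:good}
X\setminus X^\circ=\{x_1=0\},\quad \Delta=\{y_1=0\},\quad f=(x_1^{m_F},x_2,\dots,x_b).
\end{equation}
We call these points \emph{good}.

Let $u\colon\PP^1\to B$ be non-constant with $\Sigma=u^{-1}(\Delta)$ finite. We say that $u$ is \emph{admissible} if near each $p\in\Sigma$ it lifts to a germ in $X$ crossing some $F$ transversally at a good point. Let $Q\subset u^*T_B$ be the image of $T_X$ along local lifts. Near $p$, with local parameter $t$, it has the frame $t^{m_F-1}\partial_{y_1},\partial_{y_2},\dots,\partial_{y_b}$. We say that $u$ is \emph{free} if $Q$ is globally generated.

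If $u$ is free then $H^1(Q)=0$. So the nearby maps with the same contact orders with $\Delta$ form a smooth variety with tangent space $H^0(Q)$. They are again free and admissible, and they dominate $B$. A \emph{family} of free admissible curves is a connected component of the resulting space of maps. Composing with a cover $\PP^1\to\PP^1$ unramified over $\Sigma$ preserves both properties and pulls back $Q$.

\section{Proof of Theorem \ref{thm:main}}

This section is devoted to the following more precise statement.

\begin{theorem}\label{thm:core}
Let $f$ be as in Theorem \ref{thm:main}, and suppose that a free admissible curve exists. Then there is a family $M$ of free admissible curves with the following property. For $u$ in a dense subset of $M$, the union of the rational sections of $X_u=X^\circ\times_B\PP^1\to\PP^1$ is dense in $X_u$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
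By Theorem \ref{thm:base}, Theorem \ref{thm:core} applies. The curves $u$ that it provides have dense union in $B$, and the map $X^\circ\to B^\circ$ is open. Hence the sections over them, which are rational curves, have dense union in $X$.
\end{proof}

\subsection{Sections and Hodge classes}
Let $u$ be admissible and let $j\colon U=\PP^1\setminus\Sigma\to\PP^1$ be the inclusion. By the exponential sequence, a section $\sigma$ of $\cA$ over $U$ has a class $\cl(\sigma)\in H^1(U,\Lambda)$. Its reduction modulo $l$ is the obstruction to dividing $\sigma$ by $l$. Likewise, there is a class $\tau\in H^1(U,\Lambda/N)$, pulled back from $B^\circ$, such that $\sigma$ lifts through $\mu$ if and only if $\cl(\sigma)\equiv\tau$ modulo $N$.

A meromorphic section of $\cA$ over a punctured disc has torsion class, since a multiple of it extends to the identity component of the N\'eron model. Applying $\mu$ to the local lifts of $u$, we obtain:
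\begin{equation}\label{eq:tau}
\text{near each $p\in\Sigma$, $\tau$ is the reduction of an integral torsion class.}
\end{equation}

The classes in $H^1(U,\VV)$ vanishing near every puncture form the space
$$H=H^1(\PP^1,j_*\VV).$$
By \cite{Zuc79} it carries a polarized Hodge structure of weight two, whose Hodge classes are spanned by the classes of rational sections of $\cA$. Over a family of free admissible curves, these spaces form a polarized variation of Hodge structure with an integral lattice.

\begin{lemma}\label{lem:sec}
Suppose that $\VV|_U$ is irreducible over $\Q$. Let $c\in H^1(U,\Lambda)$ be congruent to $\tau$, and suppose that its rational image is a non-zero Hodge class of $H$. Then the rational sections of $X_u$ are dense in $X_u$.
\end{lemma}

\begin{proof}
Some multiple $lc$ is the class of a rational section, which is then divisible by $l$. Torsion classes come from torsion sections. Hence $c=\cl(\sigma)$ for a rational section $\sigma$, and $\sigma$ lifts to a section $\tilde\sigma$ of $X_u$.

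Let $\beta(t)\in\Lambda\otimes\R$ be the multivalued real analytic logarithm of $\sigma(t)$. The rational linear forms $\ell$ with $\ell\circ\beta$ constant form a subspace invariant under monodromy. If it were non-zero, $\beta$ would be constant and $c$ would be a real coboundary. So it is zero. By the theorems of Baire and Kronecker, $\sigma(t)$ generates a dense subgroup of its fiber for a dense set of $t$. Thus the sections $\tilde\sigma+k\sigma$, $k\in\mathbb Z$, are dense.
\end{proof}

\subsection{Consequences of the triviality of $K_X$}
Let $S\subset\Sigma$ be the set of points $p$ where the local monodromy $T_p$ of $\VV$ is non-trivial. Across $\Sigma\setminus S$ the variation and the abelian scheme extend, and by \eqref{eq:tau} so does the \'etale cover $\mu^{-1}(0)$.

Let $\cV\supset F^1$ be the flat bundle and its Hodge bundle, and let $\theta$ be the Higgs field. We identify $\cV/F^1$ with $(F^1)^\vee$. Write $\cV^{>a}$ for the Deligne extension with residues in $(a,a+1]$, and put $E=F^1\cap\cV^{>-1}$. We use the following standard facts \cite{Sch73,Zuc79}, where all norms are Hodge norms.
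\begin{itemize}
\item[(H1)] In a polarized variation on a punctured compact curve, a bounded holomorphic section of a Hodge bundle which is killed by $\theta$ is flat. (Its norm is subharmonic, hence constant.)
\item[(H2)] $E$ is the sheaf of locally square integrable sections of $F^1$, and $H^{2,0}=H^0(K_{\PP^1}\otimes E)$. Local sections of $E^\vee$ and of $\cV^{>0}$ are bounded, and so are single-valued flat sections.
\item[(H3)] If $T_p$ is non-trivial on a complex direct summand of $\VV$, then $E$ has an unbounded section near $p$ lying in this summand or in its complex conjugate.
\item[(H4)] If $T_p$ has finite order, then $E$ has an asymptotically orthogonal frame with norms $\asymp|t|^{-a_i}$, where $0\le a_i<1$. For a suitable orientation, the $e^{2\pi\sqrt{-1}a_i}$ are the eigenvalues of $T_p$ on the limit of $F^1$.
\end{itemize}

\begin{lemma}\label{lem:age}
Let $u$ be admissible.
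\begin{itemize}
\item[(i)] We have $\deg E\le\deg Q$.
\item[(ii)] If $T_p$ has finite order, then $a_1+\dots+a_g<1$.
\item[(iii)] If $\theta=0$ and $S\ne\emptyset$, then $\deg Q<\#S$.
\end{itemize}
\end{lemma}

\begin{proof}
Contraction with $\Omega$ identifies $\det Q$ with $\det F^1$ over $U$. Let $p\in\Sigma$, and let $\gamma$ be a local lift through a good point. Pull $X^\circ$ back to the polydisc with the coordinates $x_1,\dots,x_b$ of \eqref{eq:good}, and write $\Omega=dx_1\wedge\dots\wedge dx_b\wedge\varpi$. Along $u$, the section $\varpi$ of $\det F^1$ generates $\det Q$ at $p$.

Since $\int_X|\Omega|^2<\infty$, the section $\varpi$ is square integrable on the polydisc. It therefore lies in $(\bigwedge^g\cV)^{>-1}$, and so it is square integrable along $u$.

On the other hand, $\varpi(\partial_{x_{b+1}},\dots,\partial_{x_n})$ is a unit along $\gamma$. We claim that these vertical vectors have bounded norm. After a ramified base change, $\cA$ has semistable reduction. The chart \eqref{eq:good} gives a model of $X_u$ which is smooth over the disc along $\gamma$. Taking $\gamma$ as the origin, this model maps to the N\'eron model, whose Lie algebra is $E^\vee$. The claim follows from (H2).

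The vertical vectors thus pair holomorphically with $E$, which means that $\det E\subset\cO\varpi$. This gives (i). Every section of $\det E$ is then square integrable, which gives (ii). It also follows that $\det E=\cO\varpi$ if $p\notin S$.

If $\theta=0$, the metric on $\det Q$ is smooth and flat outside $S$. At $p\in S$ we have $\|\varpi\|\asymp|t|^{-a(p)}$ with $a(p)<1$. Hence $\deg Q=\sum a(p)<\#S$.
\end{proof}

Let $Q'\subset Q$ be the subsheaf of deformations which do not move the points of $S$. At $p\in S$ it has the frame $t^{m_F}\partial_{y_1},\partial_{y_2},\dots,\partial_{y_b}$.

\begin{lemma}\label{lem:rigid}
A general member of a family of free admissible curves has $S\neq\emptyset$ and $H^0(Q'(-1))=0$.
\end{lemma}

\begin{proof}
If $S=\emptyset$, then $X_u$ is a product for all members $u$, and $X$ is uniruled. This is impossible.

Next, $H^0(Q'(-\infty))$ is the kernel of the differential of $u\mapsto(S,u(\infty))$. If it is non-zero at a general $u$, then $u$ has a non-trivial deformation $u_s$ with $S$ and $u_s(\infty)$ fixed. The local systems $u_s^*\Lambda$ on $\PP^1\setminus S$ are identified with one another, and so are the covers $u_s^*\mu^{-1}(0)$. The identification respects the Hodge structure at $\infty$, hence everywhere \cite[4.1.3]{Del71}. So the $X_{u_s}$ are birational over $\PP^1$, by maps which are the identity on the fiber over $\infty$.

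Any horizontal curve of $X_u$ through a point $x$ of this fiber now deforms as a map to $X$, keeping $x$ fixed. By bend and break \cite[Proposition 3.1]{Deb01}, a rational curve passes through $x$. As $u(\infty)$ is general, $X$ is again uniruled.
\end{proof}

\begin{lemma}\label{lem:end}
Let $u$ be free and admissible, and suppose that a simple fiber lies over a point of $U$. Then $\VV|_U$ is irreducible over $\Q$, and the algebra $\cD$ of its flat endomorphisms is of type $(0,0)$.
\end{lemma}

\begin{proof}
The algebra $\cD$ is semisimple and carries a Hodge structure \cite{Del71}. Its central idempotents are of type $(0,0)$, so they are endomorphisms of the simple fiber. Hence $\VV$ is isotypic, and its complex irreducible constituents are Galois conjugate. In particular, for $p\in S$, the operator $T_p$ is non-trivial on each of them.

Suppose that $\cD^{1,-1}\ne0$. Then $F^1\otimes F^1$ has a non-zero flat section, which we may take symmetric or skew. Its image is a self-dual unitary local system $\mathbb U\subset F^1$. Let $p\in S$. Then $T_p$ has finite order on $\mathbb U$, hence on $\VV$. Its eigenvalues on $\mathbb U$ are stable under inversion, so they are $\pm1$ by Lemma \ref{lem:age}(ii). Thus $T_p^2=1$ on $\VV$, and the same lemma gives $\rk(T_p-1)=2$.

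Every constituent contributes to this rank, so $\VV_\C=\mathbb U\oplus\overline{\mathbb U}$ and $F^1=\mathbb U$. Then $T_p-1$ is an endomorphism of the simple fiber, of rank $2<2g$ on homology. This is absurd.

So $\cD$ is of type $(0,0)$. It embeds in the division algebra of endomorphisms of the simple fiber, and therefore $\VV$ is irreducible.
\end{proof}

For such a curve we may write $\VV_\C=\bigoplus_\nu\WW_\nu^{\oplus m}$ with $m\le2g$. The $\WW_\nu$ are complex variations whose local systems are irreducible, pairwise non-isomorphic and Galois conjugate. We let $\WW_{\bar\nu}\simeq\WW_\nu^\vee$ be the complex conjugate of $\WW_\nu$. The subscript $\nu$ will denote the corresponding summand of any object built from $\VV$.

As $\VV$ has no flat sections, (H1) and (H2) give $H^0(E^\vee)=0$. So $E$ is ample and $h^{2,0}=\deg E-g$. By Lemma \ref{lem:age}(i),
\begin{equation}\label{eq:index}
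h^0(Q)=\deg Q+b\ \ge\ h^{2,0}+n.
\end{equation}
Moreover $\dim H_\nu=\sum_p\rk(T_p-1)_\nu-2\rk\WW_\nu$, whence
\begin{equation}\label{eq:h11}
h^{1,1}(H_\nu)+\rk\WW_\nu=\sum_p\rk(T_p-1)_\nu-\deg E_\nu-\deg E_{\bar\nu}.
\end{equation}

\subsection{An infinitesimal Torelli theorem}
Fix a very general member $u_1$ of a family of free admissible curves. It satisfies Lemmas \ref{lem:rigid} and \ref{lem:end}, and $u_1(\infty)\in B^\circ$. Put $u_0=u_1\circ\psi$, where $\psi$ is a general polynomial of degree very large in terms of $g$. Objects attached to $u_0$ carry the index $0$. In particular $\#S_0$ is very large.

We consider the curves
$$u=u_0\circ\phi,$$
where $x=\phi(t)$ is a polynomial of degree $e\ge2$, unramified over $\Sigma_0$. Polynomials are totally ramified at $\infty$, so all these curves have the same monodromy group. Let $H^\new$ be the kernel of the trace $H\to H_0$. Its $(2,0)$-part contains the forms
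\begin{equation}\label{eq:new}
t^a\varepsilon(x)\,dt,\qquad 0\le a\le e-2,\quad\varepsilon\in H^0(E_0(-\infty)).
\end{equation}
For $\xi\in H^0(Q)$, let $\Theta_\xi$ be the Higgs field of the variation $H$ in the direction $\xi$.

\begin{proposition}\label{prop:torelli}
Let $K\subset H^0(Q)$ be the space of those $\xi$ for which $\Theta_\xi$ kills the forms \eqref{eq:new}. For $\xi\in K$, the velocities of the points of $S$ are the values of a global vector field on $\PP^1$. Moreover $\dim K\le b+2\le n$.
\end{proposition}

\begin{proof}
We start with a refinement of (H1) for $\VV$ and $\End\VV$.
\begin{itemize}
\item[($*$)] A holomorphic section of a Hodge bundle over $\C\setminus S$ which is killed by $\theta$, is bounded near $S$ and is $O(|t|^e)$ at infinity, is a polynomial in $t$ of degree at most $e$ with flat coefficients.
\end{itemize}
Indeed, let $d=\deg(\psi\circ\phi)>e$. Expand the section as $\sum_{i<d}t^i\sigma_i$, with $\sigma_i$ pulled back from the source of $u_1$. Each $\sigma_i$ is killed by $\theta$ and is bounded near the punctures. The orders at infinity of the terms are distinct modulo $d$, so each term is $O(|t|^e)$. Hence $\sigma_i$ is bounded, thus flat, and it vanishes for $i>e$.

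\smallskip
Let $\xi\in K$ be tangent to a deformation $u_s$. Let $p_i$ be the points of $S$ and $v_i$ their velocities. Write $\theta_t,\theta_s\colon F^1\to(F^1)^\vee$ for the two components of the Higgs field of $\VV$ at $s=0$. Both are symmetric.

Let $w\,dt$ be one of the forms \eqref{eq:new}. Since $\Theta_\xi$ kills it, it extends to a holomorphic family of $(2,0)$-classes with zero derivative at $s=0$. So $\nabla_sw=\nabla_th$ for a holomorphic section $h$ of $\cV$ on $\PP^1\setminus S$.

A vector field tangent to the moving puncture preserves $\cV^{>-1}$. Hence $\nabla_t(h+v_iw)\in\cV^{>-1}$ near $p_i$. The map $\nabla_t\colon\cV^{>0}\to\cV^{>-1}$ is bijective on germs. So $h+v_iw$ is the sum of a section of $\cV^{>0}$ and a flat section, and it is bounded. In particular the image of $h$ in $\cV/F^1$ is bounded, and it vanishes by (H1). We have found a section $h=h(w)$ of $F^1$, regular at infinity, such that
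\begin{equation}\label{eq:h}
\theta_th=\theta_sw,\qquad h+v_iw\ \text{ is bounded near }p_i\text{ for all }i.
\end{equation}
If $w\,dt$ and $xw\,dt$ are both of the form \eqref{eq:new}, then ($*$) applies to $xh(w)-h(xw)$ and shows that it is zero.

The bundle $E_0(-\infty)$ is a sum of line bundles of non-negative degree. So, for each $a\le e-2$, the rule $\varepsilon\mapsto h(t^a\varepsilon)$ defines an endomorphism $A_a$ of $E$ over $\C$, which is $O(|t|^e)$ at infinity. By \eqref{eq:h} we have $\theta_tA_a=t^a\theta_s$, and $A_a+v_it^a$ maps $E$ to bounded sections near $p_i$.

As $E^\vee$ has a bounded frame, $A_a$ is bounded near $S$. As $\theta_t$ and $\theta_s$ are symmetric, the endomorphism $\hat A_a=A_a\oplus A_a^\vee$ of $F^1\oplus(F^1)^\vee$ commutes with $\theta_t$. By ($*$), $\hat A_a$ is a polynomial of degree at most $e$ with coefficients in $\cD_\C$. These coefficients are self-adjoint for the polarization.

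The element $\hat A_a(p_i)+v_ip_i^a\in\cD_\C$ maps $E$ to bounded sections near $p_i$. Its image is self-dual, so with any constituent it contains the conjugate one. By (H3), this element is zero.

There are more than $2e$ points $p_i$. It follows that $A_0=-v(t)$ is a scalar polynomial with $v(p_i)=v_i$, and that $A_{e-2}=-t^{e-2}v(t)$. Therefore $\deg v\le2$, which proves the first assertion.

\smallskip
We have also obtained $\theta_s+v\theta_t=0$. Hence $\xi+v\,\partial_tu$ is a section of the subsheaf $Q''\subset Q'$ of vectors killed by the Higgs field of $\VV$ on $B^\circ$. Thus $\dim K\le3+h^0(Q'')$.

The sheaves $Q''\subset Q'$ are pulled back from $u_1$. By Lemma \ref{lem:rigid} they have no summand of positive degree, so $h^0(Q'')\le b$. If equality holds, then $Q''=Q'$ is trivial, so that $\theta=0$ and $\deg Q=\#S$. This contradicts Lemma \ref{lem:age}(iii). So $\dim K\le b+2$, and $b+2\le n$ because $g\ge2$.
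\end{proof}

\subsection{Monodromy}
From now on $e>4g$ is a multiple of $N$. Choose a disc $D_0\subset\C$ containing $\Sigma_0$. Choose $\phi$ with $e-1$ distinct critical values $y_j$, all outside the closure of $D_0$. Let $M$ be the family containing $u=u_0\circ\phi$.

Recall that the connected algebraic monodromy group of a polarized integral variation is semisimple, and that its Lie algebra contains the values of the Higgs field. It is normal in the generic Mumford--Tate group \cite{Del71,And92}. We call a linear group \emph{classical} if it is $\mathrm{SL}$, $\mathrm{SO}$ or $\mathrm{Sp}$ in its standard representation.

\begin{proposition}\label{prop:mono}
Over a connected finite \'etale cover of $M$ there is a subvariation $V\subset H$ containing $H^\new$ at $u$, with the following properties. Its connected monodromy group $G$ is almost simple over $\Q$. At every point, $G(\C)\cdot V^{1,1}$ is Zariski dense in $V_\C$.
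\end{proposition}

\begin{proof}
\emph{Step 1: double covers.} Let $P$ be the variation over $y\in\C\setminus S_0$ formed by the new parts for the polynomials $t^2+y$. The local system $P_\nu$ is the middle convolution $\mathrm{MC}_{-1}(\WW_\nu)$. By \cite{Kat96,DR00} it is irreducible and determines $\WW_\nu$, and its local monodromies $\gamma$ at the points of $S_0$ satisfy $\rk(\gamma-1)\le2g$. These $\gamma$ generate the monodromy group. The rank of $P_\nu$ is $\sum_{p\in S_0}\rk(T_p-1)_\nu\ge\#S_0$.

The Higgs field of $P$ is non-zero by Proposition \ref{prop:torelli}. Indeed, a point $p_i$ has velocity $-1/(2p_i)$, and these are not the values of a quadratic polynomial.

On the other hand, this Higgs field has rank at most $2g$. Indeed, $P^{2,0}$ consists of the forms $\varepsilon\,dx/\sqrt{x-y}$ with $\varepsilon\in H^0(E_0(-\infty))$. If $\varepsilon(y)=0$, the derivative in $y$ is again such a form. So the map $P^{2,0}\to P^{1,1}$ has rank at most $g$, and so has its transpose.

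Decompose the $P_\nu$ into irreducible modules for the monodromy Lie algebra. These modules all have the same dimension $d$, by irreducibility and Galois conjugacy. The Higgs field is non-zero on some isotypic component of some $P_\nu$. Monodromy permutes the isotypic components of $P_\nu$ transitively, so at a general $y$ it is non-zero on all of them. Hence $\rk P_\nu/d\le2g$, and $d$ is very large. By Lemma \ref{lem:group} of the appendix, the connected monodromy group of each $P_\nu$ is classical.

\smallskip
\emph{Step 2: copies of $P$ in $H$.} Join $D_0$ to the $y_j$ by disjoint arcs. Let $D_j$ be an open disc obtained by adding to $D_0$ a thin neighborhood of the $j$-th arc. Each $y_j$ defines a transposition of the $e$ sheets over $D_0$, and these transpositions are the edges of a tree.

Let $R$ be the kernel of the trace $\phi_*\Q\to\Q$. Over $D_j$ it is the direct sum of a constant sheaf and the rank one sheaf $R_j$ on which the $j$-th transposition acts by $-1$. Write $\VV$ for $j_*\VV$. The monodromy of $\VV\otimes R_j$ along $\partial D_j$ is $-1$, so
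$$P=H^1_c(D_j,\VV\otimes R_j)=H^1(D_j,\VV\otimes R_j).$$
Similarly, total ramification at infinity gives
$$H^\new=H^1(\C,\VV\otimes R)=H^1\bigl(\textstyle\bigcup D_j,\VV\otimes R\bigr).$$
Extension by zero and restriction give adjoint maps $\iota_j\colon P\to H^\new$ and $\pi_j\colon H^\new\to P$, with $\pi_j\iota_j=1$. We need three observations.
\begin{itemize}
\item[(a)] \emph{We have $H^\new=\bigoplus_j\iota_jP$.} The map $(\pi_j)_j$ is an isomorphism on cohomology relative to $D_0$, by excision. It is also one on the cohomology of $D_0$, where $R\simeq\bigoplus R_j$. By the five lemma it is bijective, and so is its adjoint.
\item[(b)] \emph{If the edges $i\ne j$ are adjacent, then $\pi_i\iota_j\neq0$ on each $P_\nu$.} Indeed $P_\nu$ surjects onto $H^1(D_0,\WW_\nu)\neq0$, and $R_j$ projects non-trivially to $R_i$ over $D_0$.
\item[(c)] \emph{The connected monodromy group $\tilde G$ of $H$ has a subgroup $G_j$ acting on $\iota_jP$ as in Step 1, and trivially on its orthogonal complement.} Move $y_j$ in $D_j\setminus\Sigma_0$, leaving the cover unchanged outside $D_j$. By the Riemann existence theorem this gives loops of polynomials, hence loops in $M$. The quotient of $\phi_*\Q$ by the extension by zero of $R_j$ does not depend on $y_j$. So these loops act trivially on $H/\iota_jP$.
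\end{itemize}

\smallskip
\emph{Step 3: the subvariation.} The algebras $\cD$ form a variation of type $(0,0)$ over $M$, which has finite monodromy. So $\tilde G$ commutes with $\cD$ and acts on each $H_\nu$.

Decompose $H_\nu$ into irreducible $\tilde G$-modules. By (c), $G_j$ acts non-trivially on exactly one of them, and this one contains $\iota_jP_\nu$. By (b) it does not depend on $j$. Call it $V_\nu$. The span $V$ of $\tilde G(\Q)\cdot\iota_1P$ then satisfies $V_\C=\bigoplus V_\nu^{\oplus m}$, and it contains $H^\new$ by (a). It is a sum of isotypic components of $\tilde G$, hence a subvariation over a finite \'etale cover of $M$.

The long root subgroups of $G_1$ act on $V_\nu$ with $\rk(\gamma-1)\le2$. Their conjugates under $G$ generate a normal subgroup. This subgroup is irreducible on $V_\nu$, because $V_\nu$ is isotypic for it and contains $P_\nu$ only once. By Lemma \ref{lem:group} it is classical. Hence so is the image of $G$ in $\mathrm{GL}(V_\nu)$.

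Suppose that $V_\nu\simeq V_{\nu'}$ as $G$-modules. Then the local systems $P_\nu$ and $P_{\nu'}$ agree up to a character. On both of them, each generator has the eigenvalue $1$ with multiplicity more than half the rank. So the character is trivial, and $\nu=\nu'$. Moreover, the cup product identifies $V_{\bar\nu}$ with $V_\nu^\vee$.

Thus $G_\C$ has exactly one simple factor for each pair $\{\nu,\bar\nu\}$. It is $\mathrm{SL}(V_\nu)$ if $\nu\neq\bar\nu$, and it is the special orthogonal or symplectic group of the cup product otherwise. The Galois group permutes these factors transitively, so $G$ is almost simple over $\Q$.

\smallskip
\emph{Step 4: orbits.} The right-hand side of \eqref{eq:h11} is multiplied by $e$ when we pass from $u_0$ to $u$. Hence
$$\dim V_\nu^{1,1}\ge h^{1,1}(H^\new_\nu)\ge e-1\ge2m.$$
A general element of $V_\C$ consists of $m$ independent vectors in each $V_\nu$. By Witt's theorem, and its evident analogue for $\mathrm{SL}$, its orbit is determined by the cup products of these vectors. The same cup products are realized by independent vectors in the spaces $V_\nu^{1,1}$, since $V_\nu^{1,1}$ is dual to $V_{\bar\nu}^{1,1}$ and has dimension at least $2m$.
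\end{proof}

\subsection{Conclusion}
Replace $M$ by the cover of Proposition \ref{prop:mono}, and put $h=\dim V^{0,2}$. We use the Ax--Schanuel theorem in the following form.

\begin{theorem}[Bakker--Tsimerman {\cite[Theorem 1.1]{BT19}}]\label{thm:AS}
Let $Y$ be a smooth variety with a polarized integral variation of Hodge structure. Let $\check D$ be the orbit of a Hodge filtration under the complex points of the connected monodromy group, and let $Z\subset\check D$ be an irreducible subvariety. Let $L\subset Y$ be a Zariski dense irreducible germ of analytic set, which a local period map sends into $Z$. Then $\dim Y-\dim L\ge\operatorname{codim}Z$.
\end{theorem}

\begin{proposition}\label{prop:subm}
For $u'$ in a dense open subset of $M$ and general $\lambda\in V^{1,1}_{u'}$, the map $T_{u'}M\to V^{0,2}_{u'}$, $\xi\mapsto\Theta_\xi\lambda$, is surjective.
\end{proposition}

\begin{proof}
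Suppose that the maximal rank of these maps is $r<h$. Choose a very general $u'\in M$. It is Hodge generic. By Proposition \ref{prop:torelli} and semicontinuity, the differential of the period map of $V$ at $u'$ has kernel of dimension at most $n$. Choose $\lambda\in V^{1,1}_{u'}$ general. Then the rank is $r$, and by Proposition \ref{prop:mono}
\begin{equation}\label{eq:trans}
\operatorname{Lie}(G_\C)\cdot\lambda+F^1V_{u'}=V_\C .
\end{equation}

Trivialize $V$ near $u'$. The projection from the total space of $F^1V$ to $V_\C$ has maximal, hence constant, rank near $(u',\lambda)$. So the locus $L$ where $\lambda$ stays in $F^1V$ is a smooth germ of codimension $r$ in $M$. By \eqref{eq:index}, $\dim L>n$.

Let $Y$ be the smooth locus of the Zariski closure of $L$. It has the same generic Mumford--Tate group as $M$. So its connected monodromy group is a normal $\Q$-subgroup of $G$, and is either trivial or $G$.

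If it is trivial, the period map is constant on $L$. Then $\dim L\le n$, a contradiction.

If it is $G$, consider the set of filtrations in $\check D$ with $\lambda\in F^1$. By \eqref{eq:trans}, it is smooth of codimension $h$ along the image of $L$. Theorem \ref{thm:AS} gives $r\ge\dim Y-\dim L\ge h$, again a contradiction.
\end{proof}

It remains to take the torsor into account.

\begin{lemma}\label{lem:coset}
There is a class $c\in H^1(U,\Lambda)$ congruent to $\tau$ whose rational image lies in $V$.
\end{lemma}

\begin{proof}
The statement is invariant under parallel transport, so we may work at $u=u_0\circ\phi$. The group $\Pi=\pi_1(D_0\setminus\Sigma_0)$ is free on loops $\gamma_p$ around the punctures. Represent $\tau_0$ by a cocycle and pull it back to $\Pi$. By \eqref{eq:tau}, it lifts to a cocycle $z\colon\Pi\to\Lambda$ with $z(\gamma_p)\in(T_p-1)\VV$ for all $p$.

The group $\pi_1(U)$ is the free product of $e$ copies of $\Pi$, one for each sheet, modulo the product of the $e$ boundary loops. These loops act trivially on $\Lambda$. Hence
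$$\bigl(z,\dots,z,(1-e)z\bigr)$$
defines a cocycle on $\pi_1(U)$. Its class is congruent to $\tau$, because $N$ divides $e$. Rationally, it vanishes near every puncture and has trace zero. So it lies in $H^\new\subset V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
We follow Green's argument \cite[Section 5.3.4]{Voi03}. Let $M'\subset M$ be a small ball. By Proposition \ref{prop:subm}, the map $\xi\mapsto\Theta_\xi\lambda$ is onto at some $u'\in M'$ for some $\lambda$, which we may take real. The projection from the bundle $V^{1,1}\cap V_\R$ over $M'$ to $V_\R$ is then a submersion at $(u',\lambda)$. So its image contains an open cone.

This cone contains a non-zero point of any translate of a lattice. By Lemma \ref{lem:coset}, it contains the non-zero image of an integral class congruent to $\tau$. This class is a Hodge class at some point of $M'$, and Lemma \ref{lem:sec} applies there.
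\end{proof}

\section{Proof of Theorem \ref{thm:base}}

We first construct curves which lift locally at all points but one, and then we repair the last point using the smoothness of $X$. The first step relies on the following result.

\begin{theorem}[Chen--Tseng {\cite[Theorem 1.1]{CT26}}]\label{thm:CT}
Let $Y$ be a projective manifold and $D$ a reduced simple normal crossings divisor. Let $C\not\subset D$ be an integral curve with $(K_Y+D)\cdot C<0$. Then through a general point of $C$ there is a rational curve, not contained in $D$, whose normalization meets $D$ in at most one point.
\end{theorem}

Let $\Delta_1,\dots,\Delta_r$ be the components of $\Delta$ dominated by divisors $F\subset X\setminus X^\circ$. For each $i$ choose such a divisor $F_i$ whose multiplicity $m_i=m_{F_i}$ is minimal. Let $B'\subset B$ be an open set obtained by adding to $B^\circ$, for each $i$, a Zariski dense open subset of $\Delta_i$ consisting of images of good points of $F_i$.

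As in \cite{LT26,CT26}, we encode the multiplicities by an auxiliary torus fibration. Let $s_i$ be the canonical section of $\cO(\Delta_i)$, and put
$$W=\bigl\{(y,z,w)\ :\ y\in B',\ \ 0\neq z_i\in\cO(-\Delta_i)_y,\ \ w_i^{m_i}=z_i(s_i(y))\ \text{ for all }i\bigr\}.$$
This is a smooth variety, and its fibers over $B^\circ$ are algebraic tori.

\begin{lemma}\label{lem:A1}
There is an algebraic family of morphisms $\C\to W$ whose projections to $B$ are non-constant and dominate $B$.
\end{lemma}

\begin{proof}
Let $\mathcal G\subset T_X$ be the saturated kernel of $df$. Let $T\subset X$ be a very general complete intersection of very ample divisors of the same class, of dimension one. It meets $X\setminus X^\circ$ only at good points, and $f(T)\subset B'$.

By Yau's theorem $T_X$ is Hermite--Einstein, so $\deg\mathcal G|_T\le0$. In case of equality $\mathcal G$ is parallel \cite[Chapter V, \S8]{Kob87}. Its leaves would then be a de Rham factor of the compact universal cover of $X$. This is impossible, since the general leaf there is a torus. So the degree is negative.

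By \eqref{eq:good}, we have $c_1(T_X/\mathcal G)=-f^*K_B-\sum(m_F-1)F$. If $F$ dominates $\Delta_i$, then $m_F(1-1/m_i)\le m_F-1$. Therefore
\begin{equation}\label{eq:neg}
\Bigl(K_B+\sum_i\bigl(1-\tfrac1{m_i}\bigr)\Delta_i\Bigr)\cdot f_*T<0.
\end{equation}

Let $\overline W$ be the normalization in $\C(W)$ of the fiber product over $B'$ of the bundles $\PP(\cO\oplus\cO(\Delta_i))$. Let $D=\overline W\setminus W$. By the Hurwitz formula, $K_{\overline W}+D$ is the pull-back of the divisor in \eqref{eq:neg}. The pair $(\overline W,D)$ is log smooth away from a closed subset which meets the preimage of $f(T)$ in codimension at least two. A general complete intersection curve $C$ in this preimage avoids that subset.

Apply Theorem \ref{thm:CT} to a log smooth compactification of $W$ which contains a neighborhood of $C$ in $\overline W$. We obtain a non-constant morphism $\C\to W$ passing over a general point of $f(T)$. It is not contained in a fiber, since that fiber is a torus. The morphisms $\C\to W$ form countably many algebraic families, so one of them has the required properties.
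\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:base}]
Let $\alpha_s$ be the family of Lemma \ref{lem:A1}, with $s$ in a small ball around a general parameter. Let $u_s\colon\PP^1\to B$ be the projections. For $\rho$ large we have $u_s(t)\in B^\circ$ whenever $\rho\le|t|<\infty$. After a substitution $t\mapsto t^k$, the maps $u_s$ lift on this region to the finite \'etale cover $\mu^{-1}(0)\subset X^\circ$. For general $s$ the lifts extend across $t=\infty$, holomorphically in $(s,t)$. We get maps $\gamma_s$ from $D^+=\{|t|\ge\rho\}\cup\{\infty\}$ to $X$. Put $D^-=\{|t|\le\rho\}$.

Fix a general $s$ and drop it from the notation. The image of $\alpha^*T_W$ over $D^-$ and the image of $\gamma^*T_X$ over $D^+$, in the meromorphic sections of $u^*T_B$, glue to a vector bundle $Q$ on $\PP^1$. The derivatives with respect to $s$ and $t$ generate $Q$ at a general point. So $Q$ is globally generated and $H^1(Q)=0$.

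Consider the Banach manifolds of maps $D^-\to W$ and $D^+\to X$ which are of H\"older class $C^{1,1/2}$ and holomorphic in the interior \cite{For07}. Let $\mathcal N$ be the set of pairs $(\alpha',\gamma')$ close to $(\alpha,\gamma)$ whose projections to $B^\circ$ agree on the circle $|t|=\rho$.

The surjections of $\alpha^*T_W$ and $\gamma^*T_X$ onto $Q$ split over the two discs. So the linearization of the matching condition is the Cousin problem for $Q$, and it has a bounded right inverse because $H^1(Q)=0$. Hence $\mathcal N$ is a Banach manifold. Since $Q$ is globally generated, evaluation at any point of $D^-$ or $D^+$ is a submersion from $\mathcal N$ to $W$ or $X$ respectively. By compactness, the same holds on some finite-dimensional submanifold of $\mathcal N$.

By Sard's theorem, a general pair $(\alpha',\gamma')$ in this submanifold has two properties. The map $\alpha'$ is transversal to the divisors $\{w_i=0\}$. The map $\gamma'$ meets $X\setminus X^\circ$ transversally and only at good points. The two projections glue to a non-constant map $u'\colon\PP^1\to B$.

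On $D^+$ this map is lifted by $\gamma'$. On $D^-$ it meets $\Delta_i$ with contact order $m_i$, at images of good points of $F_i$, so it has the required local lifts by \eqref{eq:good}. Thus $u'$ is admissible. Nearby pairs give deformations with the same contact orders, which move a general point of $u'$ in all directions. Hence $u'$ is free.
\end{proof}

\section{Appendix: Groups generated by elements of bounded drop}

We prove here the group theoretic statement used in Proposition \ref{prop:mono}. Results of this kind are well known; compare \cite[Chapter 1]{Kat02}.

\begin{lemma}\label{lem:group}
For every $r$ there is a constant $c(r)$ with the following property. Let $\Gamma\subset\mathrm{GL}(P)$ be an irreducible complex linear group generated by elements $\gamma$ with $\rk(\gamma-1)\le r$. Suppose that the Lie algebra $\mathfrak g$ of its Zariski closure is semisimple, and that every irreducible $\mathfrak g$-submodule of $P$ has dimension greater than $c(r)$. Then $\mathfrak g$ is $\mathfrak{sl}(P)$, $\mathfrak{so}(P)$ or $\mathfrak{sp}(P)$.
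\end{lemma}

\begin{proof}
Below, ``large'' means large in terms of $r$. By Schur's lemma, some generator $\gamma$ fails to commute with some $x\in\mathfrak g$. Then $\gamma x\gamma^{-1}-x$ is a non-zero element of $\mathfrak g$ of rank at most $2r$. By Borel's fixed point theorem, the closure of its orbit in $\PP(\mathfrak g)$ contains the highest root line of a simple ideal $\mathfrak g_1$. So the long root elements of $\mathfrak g_1$ have rank at most $2r$ on $P$.

Let $W\otimes U\subset P$ be a non-trivial isotypic component for $\mathfrak g_1$, with $W$ irreducible. Then $\dim U\le2r$. This component is stable under $\mathfrak g$, so $\dim W$ is large.

If $\mathfrak g_1$ is generated by $k$ long root elements, then $\dim W\le2rk$. For the exceptional algebras we can take $k\le248$. For a classical algebra of rank $\ell$ we can take $k\le4\ell$, since each Chevalley generator is a sum of at most two long root elements. Hence $\mathfrak g_1$ is classical of large rank, and $\dim W\le8r\ell$. Apart from the standard module and its dual, the non-trivial irreducible modules have dimension at least $\ell^2/2$. So $\mathfrak g_1$ is $\mathfrak{sl}(W)$, $\mathfrak{so}(W)$ or $\mathfrak{sp}(W)$.

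Let $\gamma$ be any generator. The space $\gamma(W\otimes U)$ meets $W\otimes U$ non-trivially, so the ideal $\gamma\mathfrak g_1\gamma^{-1}$ acts non-trivially on $W\otimes U$. It is too large to embed in $\mathfrak{gl}(U)$, so it equals $\mathfrak g_1$. Thus $\gamma$ preserves $W\otimes U$, and $P=W\otimes U$ by irreducibility.

Since $\gamma$ normalizes $\mathfrak g_1$, it has the form $\gamma'\otimes\gamma''$. If $\gamma''$ is not scalar, restrict it to an invariant plane on which it is not scalar. One finds $\rk(\gamma-1)\ge\dim W$, which is impossible. So $\gamma''$ is scalar for every generator. Hence $\dim U=1$ and $\mathfrak g=\mathfrak g_1$.
\end{proof}

\end{document}
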